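\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\ed}{\operatorname{ergdim}}
\newcommand{\gd}{\operatorname{gd}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Ex}{\operatorname{Ex}}

\title{On the ergodic dimension of handlebody groups and Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

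\begin{document}
\begin{abstract}
We compute Gaboriau's ergodic dimension for three families of groups of mapping classes. It is $2g-2$ for the handlebody group of genus $g$, it is $2g-1$ for the Torelli group of a genus $g$ surface with one boundary component, and it is $n+3$ for the mapping class group of a genus two surface with $n$ marked points. As a consequence, the ergodic dimension of a group can be smaller, by an arbitrarily large amount, than the geometric dimension of every group measure equivalent to it.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Main results}
Ergodic dimension was introduced by Gaboriau in \cite{Gab02} as the counterpart of geometric dimension in measured group theory. The purpose of this article is to compute it for some of the standard groups of surface topology.

Let $\Gamma$ be a countable group with an essentially free, measure preserving action on a standard probability space $X$. The \emph{geometric dimension} $\gd(\Gamma\curvearrowright X)$ is the least dimension of an equivariant measurable field of contractible simplicial complexes over $X$ whose space of vertices has a measurable fundamental domain.

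\begin{defn}
The \emph{ergodic dimension} $\ed(\Gamma)$ is the minimum of $\gd(\Gamma\curvearrowright X)$ over all such actions.
\end{defn}

This is an invariant of measure equivalence. It is at most the geometric dimension of any group measure equivalent to $\Gamma$, and it is at least $d$ if the $\ell^2$-Betti number $\beta_d(\Gamma)$ is nonzero.

Let $\Mod_{g,n}$ be the mapping class group of a closed oriented surface of genus $g$ with $n$ marked points, and write $\Mod_g=\Mod_{g,0}$. Regard the surface as the boundary of a handlebody. The \emph{handlebody group} $\cH_g\subseteq\Mod_g$ consists of the classes that extend to the handlebody. It contains the \emph{Luft subgroup} $\cT_g$, generated by the Dehn twists about curves that bound discs in the handlebody. The \emph{Torelli group} $\cI_g\subseteq\Mod_g$ is the kernel of the action on first homology. Let $\cI_g^1$ be the Torelli group of a genus $g$ surface with one boundary component. Its \emph{Johnson kernel} $\cK_g^1$ is the subgroup generated by the twists about separating curves.

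\begin{prob}\label{prob-main}
Determine the ergodic dimension of these groups. Is it the least geometric dimension of a group in their measure equivalence class?
\end{prob}

The closest earlier results known to us are the following.
\begin{enumerate}
\item Hjorth \cite{Hjo06} showed that a group of ergodic dimension one is measure equivalent to a free group. So the second question has a positive answer for all groups of ergodic dimension one.
\item Conley--Gaboriau--Marks--Tucker-Drob \cite{CGMT} proved that the fundamental group of a closed aspherical manifold of dimension $d\geq2$ has ergodic dimension at most $d-1$.
\item Gaboriau--No\^us \cite{GN21} proved that $\beta_{2n-3}(\mathrm{Out}(F_n))\neq0$. Hence the ergodic dimension of $\mathrm{Out}(F_n)$ is its virtual cohomological dimension.
\item The $\ell^2$-Betti number of $\Mod_{g,n}$ in degree $3g-3+n$ is nonzero, by work of Gromov, McMullen and Harer--Zagier; see \cite[Appendix D]{Kid08}. By Harer \cite{Har86}, this degree is the virtual cohomological dimension exactly when $g\leq1$ or $(g,n)=(2,0)$. This settles those cases.
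\item For $g\geq2$, Hirose \cite{Hir} showed that $\cH_g$ has virtual cohomological dimension $4g-5$. Bestvina--Bux--Margalit \cite{BBM10} showed that $\cI_g$ has cohomological dimension $3g-5$, from which one gets $3g-2$ for $\cI_g^1$. These numbers bound the ergodic dimension from above.
\end{enumerate}

We show that the bounds in (5) are far from the truth.

\begin{thm}[Theorem \ref{thm-handlebody}, Theorem \ref{thm-torelli}, and Theorem \ref{thm-mcg}]\label{thm-main}
Let $g\geq2$ and $n\geq0$.
\begin{enumerate}
\item We have $\ed(\cH_g)=\ed(\cT_g)=2g-2$.
\item We have $\ed(\cI_g^1)=\ed(\cK_g^1)=2g-1$.
\item We have $\ed(\Mod_{2,n})=n+3$.
\end{enumerate}
\end{thm}

The groups in (2) have infinite centre, so all of their $\ell^2$-Betti numbers vanish. The theorem nevertheless shows that the measure equivalence class of each of them determines $g$.

Together with a rigidity theorem of Hensel--Horbez \cite{HH21}, part (1) answers the second question in Problem \ref{prob-main} negatively.

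\begin{cor}[Corollary \ref{cor-gap}]
Let $g\geq3$. If a countable group measure equivalent to $\cH_g$ acts properly on a contractible CW complex, then this complex has dimension at least $\ed(\cH_g)+2g-3$.
\end{cor}

\begin{rmk}
Two cases of Problem \ref{prob-main} are not settled here. For the Torelli group of a closed surface we prove that $\ed(\cI_g\times\ZZ)=2g-2$, and that $\ed(\cI_g)$ is $2g-3$ or $2g-2$. For $g\geq3$ we do not decide between these two values. For the full mapping class group in genus $g\geq3$ we only obtain
$$3g-3+n\leq\ed(\Mod_{g,n})\leq4g-5+n.$$
When $n\geq1$, the upper bound is one less than the virtual cohomological dimension.
\end{rmk}

\subsection{Overview of the proof}
Two kinds of groups become smaller in the measured setting. A free abelian group has ergodic dimension at most one, whatever its rank, and a closed surface group has ergodic dimension one. Our groups are assembled from groups of commuting Dehn twists and from point-pushing subgroups, so both savings are available. The task is to make them simultaneously.

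In \S\ref{section-general} we prove measured versions of two classical estimates for cohomological dimension: Quillen's inequality for an action on a contractible complex \cite[Proposition 11]{Ser71}, and subadditivity in extensions. The argument adapts the usual rebuilding of a complex of spaces; see \cite[\S6.1]{Geo08}, and \cite{ABFG} for a quantitative form. Extensions of measured groupoids were studied homologically by Sauer--Thom \cite{ST10}.

A direct induction with these estimates loses one dimension whenever a new group of twists appears. To avoid this, in \S\ref{section-twist} we introduce a relative invariant $\td(\Gamma)$, the \emph{twist dimension}, which vanishes on groups of commuting twists. It satisfies $\ed(\Gamma)\leq\td(\Gamma)+1$, so the twists are counted only once, at the end. The main estimate is the following.

\begin{prop}[Proposition \ref{prop-td-handlebody} and Proposition \ref{prop-td-torelli}]
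For $g\geq2$, the groups $\cH_g$ and $\cI_g$ have twist dimension at most $2g-3$.
\end{prop}

For $\cH_g$ we use the poset of disc systems that cut the handlebody into balls. For $\cI_g$ we use the complex of cycles of \cite{BBM10}. Our count on that complex is modelled on the one by which Bestvina--Bux--Margalit show that the Johnson kernel of a closed surface has cohomological dimension $2g-3$; see also Minahan \cite{Min23}.

The lower bounds are proved in \S\ref{section-values}. They come from mapping classes supported on a planar subsurface, through a theorem of Gaboriau--No\^us on $\ell^2$-Betti numbers in the top degree.

\subsection{Notations and conventions}
All groups are countable. A \emph{free action} on a probability space is an essentially free, measure preserving action on a standard probability space. Invariant null sets are discarded without comment.

We write $\PMod_{g,n}\subseteq\Mod_{g,n}$ for the subgroup fixing each marked point, and we always assume $2g-2+n>0$. A \emph{multicurve} is a possibly empty set of pairwise disjoint, pairwise non-isotopic, essential simple closed curves, up to isotopy. The Dehn twist about $c$ is $T_c$. For a multicurve $\sigma$, let $A_\sigma$ be the free abelian group generated by the $T_c$ with $c\in\sigma$. We refer to \cite{FM12} for standard facts on mapping class groups.

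\section{Inequalities for ergodic dimension}\label{section-general}
This section concerns arbitrary groups. Its goal is Theorem \ref{thm-inequalities}.

\subsection{Known properties}\label{subsection-known}
We use the following facts from \cite{Gab02}.
\begin{enumerate}
\item If $\Lambda\subseteq\Gamma$, then $\ed(\Lambda)\leq\ed(\Gamma)$. Also, $\ed(\Gamma)$ is at most the geometric dimension of $\Gamma$.
\item Ergodic dimension is invariant under measure equivalence, and in particular under passage to a subgroup of finite index.
\item If $\beta_d(\Gamma)\neq0$, then $\ed(\Gamma)\geq d$.
\end{enumerate}
Amenable groups have ergodic dimension at most one by the Ornstein--Weiss theorem \cite{OW80}. So do free groups, by (1). So do the fundamental groups of closed hyperbolic surfaces, by (2), because they and $F_2$ are lattices in $\mathrm{PSL}_2(\RR)$.

The lower bounds rest on two further results.

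\begin{thm}\label{thm-l2}
Let $\Lambda$ be a subgroup of $\Gamma$, and let $d\geq1$.
\begin{enumerate}
\item \textup{(\cite[Th\'eor\`eme 6.6]{Gab02})} Suppose that $\Lambda$ is infinite and normal, and that $\Gamma/\Lambda$ is infinite and amenable. If $\beta_d(\Lambda)$ is finite, then $\beta_d(\Gamma)=0$.
\item \textup{(\cite[\S1]{GN21})} If $\ed(\Gamma)\leq d$ and $\beta_d(\Lambda)\neq0$, then $\beta_d(\Gamma)\neq0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-times-Z}
If $d\geq1$ and $\beta_d(\Lambda)\neq0$, then $\ed(\Lambda\times\ZZ)\geq d+1$.
\end{cor}
\begin{proof}
We have $\beta_d(\Lambda\times\ZZ)=0$ by the K\"unneth formula. Apply Theorem \ref{thm-l2}(2).
\end{proof}

\subsection{Fields of simplicial sets}
Fix a free action $\Gamma\curvearrowright X$. We work with simplicial sets, so that every choice below is made from a countable set and can be made measurably.

A \emph{$\Gamma$-set over $X$} is a standard Borel $\Gamma$-space with a countable-to-one equivariant Borel map to $X$. It is \emph{smooth} if it has a Borel fundamental domain. A $\Gamma$-set that maps equivariantly to a smooth one is smooth. A \emph{field} $Y$ is a simplicial object in $\Gamma$-sets over $X$, so its fibres $Y_x$ are countable simplicial sets. We call $Y$ smooth if its vertices form a smooth $\Gamma$-set; its $p$-simplices then do so for every $p$. Dimension and contractibility refer to the fibres. An \emph{equivalence} is a morphism of fields that is a weak homotopy equivalence on each fibre. We write $Y\simeq Z$ if $Y$ and $Z$ are joined by a finite zigzag of equivalences.

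The number $\gd(\Gamma\curvearrowright X)$ is the least dimension of a smooth contractible field. Indeed, consider a field of simplicial complexes whose vertices have a fundamental domain $D$. Since the action on $X$ is free, the vertex set of each fibre injects into $D$. A Borel linear order on $D$ therefore orders the vertices invariantly, which gives a field of simplicial sets. Conversely, the Kan subdivision $\sd Y_x$ of a simplicial set realizes to a regular CW complex \cite[\S4.6]{FP90}. The order complex of its face poset is a simplicial complex, canonically attached to $Y_x$, of the same dimension and homotopy type.

\begin{defn}
A field $Y'$ is obtained from $Y$ by \emph{attaching $m$-cells} if it arises as follows. There are a smooth $\Gamma$-set $J$ over $X$, an invariant Borel function $k\colon J\to\ZZ_{\geq0}$, and an equivariant Borel family of simplicial maps
$$\alpha_j\colon\sd^{k(j)}\partial\Delta^m\to Y_x,\qquad j\in J_x,$$
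and $Y'_x$ is formed by gluing $\sd^{k(j)}\Delta^m$ to $Y_x$ along each $\alpha_j$. We write $\dim(Y',Y)\leq d$ if $Y'$ is obtained from $Y$ by finitely many such steps with $m\leq d$.
\end{defn}

If $\dim(Y,\emptyset)\leq d$, then $Y$ is smooth of dimension at most $d$.

\begin{lemma}\label{lemma-transfer}
Suppose that $\dim(Y',Y)\leq d$ and $Y\simeq Z$. Then there is a field $Z'$ with $\dim(Z',Z)\leq d$ and $Z'\simeq Y'$.
\end{lemma}
\begin{proof}
We may assume that $Y'$ is obtained in one step, and that $Y$ and $Z$ are joined by one equivalence. If the equivalence goes from $Y$ to $Z$, compose the attaching maps with it. So assume that we have an equivalence $f\colon Z\to Y$.

Let $j\in J_x$, and regard $\alpha_j$ as a map $\partial\Delta^m\to\Ex^\infty Y_x$. The map $\Ex^\infty f_x$ is a homotopy equivalence of Kan complexes. Hence there are a map $\alpha'_j\colon\partial\Delta^m\to\Ex^\infty Z_x$ and a homotopy $h_j$ from $\alpha_j$ to $f\alpha'_j$. Their sources are finite, so for some $l(j)\geq k(j)$ they are given by simplicial maps
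$$\alpha'_j\colon\sd^{l(j)}\partial\Delta^m\to Z_x,\qquad h_j\colon\sd^{l(j)}(\partial\Delta^m\times\Delta^1)\to Y_x.$$
For each $j$ there are only countably many such data. By the Lusin--Novikov theorem we can choose them in a Borel way on a fundamental domain of $J$. We then extend the choice equivariantly.

Let $Z'$ be obtained from $Z$ by attaching $m$-cells along the $\alpha'_j$. Let $W$ be obtained from $Y$ by gluing in $\sd^{l(j)}(\Delta^m\times\Delta^1)$ along the $h_j$. For $e=0,1$, let $W_e\subseteq W$ be the union of $Y$ and the images of the $\sd^{l(j)}(\Delta^m\times\{e\})$. Both inclusions $W_e\subseteq W$ are equivalences. By the gluing lemma for weak equivalences, the last vertex maps induce an equivalence $W_0\to Y'$, and $f$ induces an equivalence $Z'\to W_1$.
\end{proof}

Let $\Lambda\subseteq\Gamma$ be a subgroup and let $U\subseteq X$ be a $\Lambda$-invariant Borel set. Then $\Gamma\times_\Lambda U$ is a $\Gamma$-set over $X$ through the map $(\gamma,x)\mapsto\gamma x$.

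\begin{prop}\label{prop-rebuilding}
Let $K$ be a contractible field, not necessarily smooth, and let $d\geq0$ be an integer. Suppose that, for every $p$, the nondegenerate $p$-simplices of $K$ form a countable disjoint union of $\Gamma$-sets $\Gamma\times_\Lambda U$ with
$$\gd(\Lambda\curvearrowright X)+p\leq d.$$
Then $\gd(\Gamma\curvearrowright X)\leq d$.
\end{prop}
\begin{proof}
We show by induction on $p$ that the skeleton $K^{(p)}$ satisfies $K^{(p)}\simeq Z_p$ for some field $Z_p$ with $\dim(Z_p,\emptyset)\leq d$. This suffices because $K=K^{(d)}$. We start from $K^{(-1)}=Z_{-1}=\emptyset$.

Let $J=\bigsqcup_i\Gamma\times_{\Lambda_i}U_i$ be the $\Gamma$-set of nondegenerate $p$-simplices. For each $i$, choose a smooth contractible field $F_i$ for $\Lambda_i\curvearrowright X$ of dimension at most $d-p$. Then
$$F=\bigsqcup_i\Gamma\times_{\Lambda_i}(F_i|_{U_i})$$
is a smooth field for $\Gamma$, and the projection $F\to J$ is an equivalence. Let $Y'$ be obtained by gluing $F\times\Delta^p$ to $K^{(p-1)}$ along
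$$F\times\partial\Delta^p\to J\times\partial\Delta^p\to K^{(p-1)}.$$
The natural map $Y'\to K^{(p)}$ is an equivalence by the gluing lemma. The nondegenerate simplices of $F\times\Delta^p$ have dimension at most $d$ and form smooth $\Gamma$-sets. Attaching those outside $F\times\partial\Delta^p$ in order of dimension shows that $\dim(Y',K^{(p-1)})\leq d$. Lemma \ref{lemma-transfer} now gives $Z_p\simeq Y'$ with $\dim(Z_p,Z_{p-1})\leq d$.
\end{proof}

\subsection{Actions on complexes and extensions}

\begin{thm}\label{thm-inequalities}
Let $\Gamma$ be a group.
\begin{enumerate}
\item Suppose that $\Gamma$ acts on a countable contractible regular CW complex, permuting the cells. Let $\Gamma_e$ be the stabilizer of a cell $e$. Then
$$\ed(\Gamma)\leq\sup_e\big(\ed(\Gamma_e)+\dim e\big).$$
\item If $N\subseteq\Gamma$ is a normal subgroup, then
$$\ed(\Gamma)\leq\ed(N)+\ed(\Gamma/N).$$
\end{enumerate}
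\end{thm}
\begin{proof}
We first note that, given countably many subgroups $\Lambda_i\subseteq\Gamma$, there is a free action $\Gamma\curvearrowright X$ with $\gd(\Lambda_i\curvearrowright X)=\ed(\Lambda_i)$ for all $i$. Choose a free action $\Lambda_i\curvearrowright X_i$ that realizes $\ed(\Lambda_i)$. The co-induced action of $\Gamma$ on $X_i^{\Gamma/\Lambda_i}$ has a $\Lambda_i$-equivariant factor map to $X_i$. Let $X$ be the product of these actions with any free action of $\Gamma$. Smooth contractible fields pull back along factor maps, so $X$ has the required property. So does its product with any further measure preserving action.

For (1), let $L$ be the barycentric subdivision of the complex, regarded as a simplicial set. A $p$-simplex of $L$ is a chain of cells $e_0<\dots<e_p$. Its stabilizer lies in $\Gamma_{e_p}$, and $p\leq\dim e_p$. Choose $X$ as above for the stabilizers of all simplices of $L$, and apply Proposition \ref{prop-rebuilding} to the field $X\times L$.

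For (2), put $Q=\Gamma/N$. Choose a free action $Q\curvearrowright X'$ with a smooth contractible field $K'$ of dimension $\ed(Q)$. Choose a free action $\Gamma\curvearrowright X$ with $\gd(N\curvearrowright X)=\ed(N)$ and with an equivariant factor map $r\colon X\to X'$. By the Lusin--Novikov theorem, a fundamental domain for the nondegenerate $p$-simplices of $K'$ splits into countably many Borel sets that inject into $X'$. Let $D_i\subseteq X'$ be their images. The sets $r^{-1}(D_i)$ are $N$-invariant, and the nondegenerate $p$-simplices of $r^*K'$ form the $\Gamma$-set $\bigsqcup_i\Gamma\times_Nr^{-1}(D_i)$. Apply Proposition \ref{prop-rebuilding} to $r^*K'$.
\end{proof}

\section{Dimension relative to Dehn twists}\label{section-twist}
In this section we prove the upper bounds. We first set up the relative invariant, and then treat point-pushing, handlebody groups and Torelli groups in turn.

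\subsection{Twist dimension}
By a \emph{group of mapping classes} we mean a subgroup $\Gamma$ of a finite product $\prod_i\Mod_{g_i,n_i}$. A \emph{twist subgroup} of $\Gamma$ is a subgroup contained in $\prod_iA_{\sigma_i}$ for some multicurves $\sigma_i$. The trivial group is a twist subgroup.

\begin{defn}
The \emph{twist dimension} $\td(\Gamma)$ is the least $d\in\ZZ_{\geq0}\cup\{\infty\}$ such that every homomorphism $f\colon E\to\Gamma$ from a countable group satisfies
$$\ed(E)\leq d+\sup_A\ed\big(f^{-1}(A)\big),$$
where $A$ runs through the twist subgroups of $\Gamma$.
\end{defn}

Twist dimension does not increase on passing to a subgroup, and it is zero for a twist subgroup.

\begin{lemma}\label{lemma-td}
Let $\Gamma$ and $\Gamma'$ be groups of mapping classes.
\begin{enumerate}
\item If $f\colon E\to\Gamma$ has amenable kernel, then $\ed(E)\leq\td(\Gamma)+1$.
\item If $A$ is a normal twist subgroup of $\Gamma$, then $\td(\Gamma)\leq\ed(\Gamma/A)$.
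\item For an action as in Theorem \ref{thm-inequalities}(1), we have $\td(\Gamma)\leq\sup_e(\td(\Gamma_e)+\dim e)$.
\item For a homomorphism $\rho\colon\Gamma\to\Gamma'$, we have
$$\td(\Gamma)\leq\td(\Gamma')+\sup_{A'}\td\big(\rho^{-1}(A')\big),$$
where $A'$ runs through the twist subgroups of $\Gamma'$.
\item We have $\td(\Gamma\times\Gamma')\leq\td(\Gamma)+\td(\Gamma')$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), every group $f^{-1}(A)$ is amenable.

Now let $f\colon E\to\Gamma$ be arbitrary. For (2), apply Theorem \ref{thm-inequalities}(2) to the normal subgroup $f^{-1}(A)$ of $E$, and note that the quotient embeds in $\Gamma/A$. For (3), let $E$ act on the complex through $f$. Apply Theorem \ref{thm-inequalities}(1), and then the definition of $\td(\Gamma_e)$ to $f^{-1}(\Gamma_e)\to\Gamma_e$. For (4), apply the definition first to $\rho f$, and then to each map $(\rho f)^{-1}(A')\to\rho^{-1}(A')$.

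Finally, let $A'$ be a twist subgroup of $\Gamma'$. A product of twist subgroups is a twist subgroup, so (4) for the projection $\Gamma\times A'\to\Gamma$ gives $\td(\Gamma\times A')\leq\td(\Gamma)$. Then (4) for the projection $\Gamma\times\Gamma'\to\Gamma'$ gives (5).
\end{proof}

\subsection{Point-pushing}
Let $S$ be a surface of genus $g$ with $n$ punctures. Recall the Birman exact sequence
$$1\to\pi_1(S)\to\PMod_{g,n+1}\xrightarrow{\rho}\PMod_{g,n}\to1.$$
Since $\ed(\pi_1(S))\leq1$, Theorem \ref{thm-inequalities}(2) gives
\begin{equation}\label{eq-birman}
\ed(\PMod_{g,n+1})\leq\ed(\PMod_{g,n})+1.
\end{equation}
The group $\PMod_{0,3}$ is trivial, so in particular $\ed(\PMod_{0,n})\leq n-3$. We also need a relative form of \eqref{eq-birman}.

\begin{lemma}\label{lemma-birman}
For every subgroup $\Gamma\subseteq\PMod_{g,n}$, we have $\td(\rho^{-1}(\Gamma))\leq\td(\Gamma)+1$.
\end{lemma}
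\begin{proof}
By Lemma \ref{lemma-td}(4), it suffices to show that $G=\rho^{-1}(A_\sigma)$ has twist dimension at most one for every multicurve $\sigma$ on $S$. If $\sigma$ is empty, then $G=\pi_1(S)$, and we apply Lemma \ref{lemma-td}(2) with $A=1$.

Suppose that $\sigma$ is nonempty. An element of $\PMod_{g,n+1}$ is the same as an element of $\PMod_{g,n}$ together with a lift to the universal cover of $S$. Thus $G$ acts on the tree dual to the preimage of $\sigma$. There are no inversions, because $A_\sigma$ preserves the two sides of each curve of $\sigma$. We describe the stabilizers up to conjugacy.

Consider a vertex lying over a component $C$ of $S\smallsetminus\sigma$. Place the new marked point in $C$, and let $\tilde\sigma$ denote $\sigma$ regarded as a multicurve on the resulting surface. The group $A_{\tilde\sigma}$ fixes the vertex, commutes with $\pi_1(C)$, and maps isomorphically onto $A_\sigma$. The stabilizer of the vertex in $\pi_1(S)$ is $\pi_1(C)$. Hence its stabilizer in $G$ is $A_{\tilde\sigma}\times\pi_1(C)$. As $\pi_1(C)$ is free, this group has twist dimension at most one by Lemma \ref{lemma-td}(2).

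Consider an edge lying over $c\in\sigma$. Place the new marked point on $c$. Form a multicurve $\sigma'$ by replacing $c$ with two parallel curves $c'$ and $c''$, one on each side of the point. The group $A_{\sigma'}$ fixes the edge and maps onto $A_\sigma$. It contains $T_{c'}T_{c''}^{-1}$, which pushes the point around $c$ and generates the stabilizer of the edge in $\pi_1(S)$. Hence the stabilizer of the edge in $G$ is $A_{\sigma'}$, which has twist dimension zero.

Lemma \ref{lemma-td}(3) now gives $\td(G)\leq1$.
\end{proof}

\subsection{Handlebody groups}
Let $V$ be a handlebody of genus $g\geq2$. A \emph{disc system} is a nonempty multicurve on $\partial V$ whose curves bound discs in $V$. It is \emph{simple} if these discs cut $V$ into balls. A simple system has at least $g$ curves. Let $\cS(V)$ be the poset of simple systems, ordered by inclusion.

\begin{prop}[{\cite{Gia11}; see also \cite{PW24}}]\label{prop-simple}
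The order complex of $\cS(V)$ is contractible.
\end{prop}
\begin{proof}
We recall how this follows from the known contractibility of the disc complex of a handlebody of positive genus, with any number of marked spots on its boundary \cite{McC91,Gia11}. In particular, the poset $P$ of all disc systems is contractible. For $\sigma\in P$, the poset $P_{>\sigma}$ is the face poset of the join of the disc complexes of the spotted handlebodies obtained by cutting along $\sigma$. If $\sigma$ is not simple, one of these handlebodies has positive genus, so $P_{>\sigma}$ is contractible.

Remove the non-simple systems from $P$ in order of increasing cardinality. Each is minimal at the time of its removal and has contractible link $P_{>\sigma}$. So the homotopy type never changes.
\end{proof}

\begin{prop}\label{prop-td-handlebody}
For $g\geq2$, we have $\td(\cH_g)\leq2g-3$.
\end{prop}
\begin{proof}
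Let $\sigma$ be a simple system of $k$ curves, and let $G_\sigma$ be its stabilizer in $\Mod_g$. The components of $\partial V\smallsetminus\sigma$ are spheres with $n_i\geq3$ holes. Completing $\sigma$ to a pants decomposition shows that $\sum_i(n_i-3)=3g-3-k$. The group $A_\sigma$ is normal in $G_\sigma$, and $G_\sigma/A_\sigma$ contains $\prod_i\PMod_{0,n_i}$ with finite index. By Lemma \ref{lemma-td}(2), Theorem \ref{thm-inequalities}(2) and \eqref{eq-birman},
$$\td(G_\sigma)\leq\sum_i\ed(\PMod_{0,n_i})\leq3g-3-k.$$

Now let $\cH_g$ act on the order complex of $\cS(V)$. Consider a simplex $\sigma_0<\dots<\sigma_p$, and put $k=|\sigma_p|$. Since $|\sigma_0|\geq g$, we have $p\leq k-g$. The stabilizer of the simplex lies in $G_{\sigma_p}$. So the sum of $p$ and the twist dimension of the stabilizer is at most
$$(k-g)+(3g-3-k)=2g-3.$$
We conclude by Proposition \ref{prop-simple} and Lemma \ref{lemma-td}(3).
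\end{proof}

\subsection{Torelli groups}
Let $\cI_{g,n}\subseteq\PMod_{g,n}$ be the kernel of the action on the first integral homology of the \emph{closed} surface $S_g$. Thus $\cI_{g,0}=\cI_g$, and $\cI_{g,n+1}$ is the full preimage of $\cI_{g,n}$ in the Birman sequence. We use the following description of the complex of cycles.

\begin{thm}[{\cite[Theorem E and Lemma 2.1]{BBM10}}]\label{thm-cycles}
For $g\geq2$, the group $\cI_g$ acts on a contractible complex of convex polytopes whose cells are equivariantly indexed by certain nonempty oriented multicurves consisting of nonseparating curves. The cell indexed by $\sigma$ has dimension $N-1$, where $N$ is the number of components of $S_g\smallsetminus\sigma$.
\end{thm}

\begin{prop}\label{prop-td-torelli}
We have $\td(\cI_{g,n})\leq2g-3+n$.
\end{prop}
\begin{proof}
We use induction on $g$. By Lemma \ref{lemma-birman}, the statement for $(g,n)$ implies the statement for $(g,n+1)$. The groups $\cI_{0,3}$ and $\cI_{1,1}$ are trivial, which settles $g\leq1$. It remains to treat $g\geq2$ and $n=0$.

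Let $\sigma$ index a cell of the complex of cycles, and let $\Gamma_\sigma\subseteq\cI_g$ be its stabilizer. Let the components of $S_g\smallsetminus\sigma$ have genus $g_i$ and $n_i$ ends, for $1\leq i\leq N$. Then $g_i<g$, and additivity of the Euler characteristic gives
$$\sum_{i=1}^N(2g_i-2+n_i)=2g-2.$$

By a theorem of Ivanov \cite[Theorem 1.2]{Iva92}, an element of the Torelli group that preserves a multicurve preserves each of its curves, the two sides of each curve, and each complementary component. So cutting along $\sigma$ defines a homomorphism $\Gamma_\sigma\to\prod_i\PMod_{g_i,n_i}$, with kernel contained in $A_\sigma$. The first homology of the $i$-th component with its ends filled in is naturally a subquotient of $H_1(S_g;\ZZ)$. Therefore we obtain a homomorphism
$$\Gamma_\sigma\to\prod_{i=1}^N\cI_{g_i,n_i}.$$
The preimage of a twist subgroup supported on a multicurve $\tau$ lies in $A_{\sigma\cup\tau}$, so it is a twist subgroup. By Lemma \ref{lemma-td}(4), Lemma \ref{lemma-td}(5) and the induction hypothesis,
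$$\td(\Gamma_\sigma)\leq\sum_{i=1}^N(2g_i-3+n_i)=2g-2-N.$$
The cell has dimension $N-1$. Lemma \ref{lemma-td}(3) gives $\td(\cI_g)\leq2g-3$.
\end{proof}

\section{Ergodic dimension of groups of mapping classes}\label{section-values}
In this section we construct the subgroups that give the lower bounds, and we prove the main results.

\subsection{Planar subsurfaces}\label{subsection-planar}
Let $g\geq2$. Let $S$ be a compact oriented surface of genus $g$ with $b\in\{0,1\}$ boundary components. Choose disjoint curves $a_1,\dots,a_g$ whose complement is connected. If $b=0$, choose them to bound discs in the handlebody. Cutting along them gives a sphere $P$ with $m=2g+b$ boundary components. Put $\Pi=\PMod_{0,m}$.

The mapping class group of $P$ relative to its boundary is $\ZZ^m\times\Pi$, where $\ZZ^m$ is generated by the boundary twists \cite[\S9.3]{FM12}. The kernel of its map to the mapping class group of $S$ is generated by the $g$ differences of the twists about the two copies of each $a_i$ \cite[Theorem 3.18]{FM12}. So the image is a subgroup
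$$B\cong\ZZ^{g+b}\times\Pi.$$
The first factor is generated by the $T_{a_i}$ and, if $b=1$, by the twist $T_\partial$ about the boundary of $S$. The whole group $B$ is generated by twists about curves in $P$.

Let $\Pi'$ and $\Pi''$ be the first and second derived subgroups of $\Pi$.

\begin{lemma}\label{lemma-planar}
With these notations, the following hold.
\begin{enumerate}
\item We have $\beta_{2g-3+b}(\Pi'')\neq0$.
\item The group $\Pi'$ lies in the Torelli group of $S$.
\item If $b=0$, then $B\subseteq\cT_g$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\beta_{m-3}(\Pi)\neq0$ by \cite[Appendix D]{Kid08}. Since $m\geq4$, the group $\Pi$ surjects onto $\PMod_{0,4}\cong F_2$. Hence $\Pi''$ is infinite, and $\Pi/\Pi''$ is infinite and solvable. Theorem \ref{thm-l2}(1) gives (1).

Any two curves in $P$ have algebraic intersection number zero. So the twists about them act on $H_1(S;\ZZ)$ by commuting transvections. Thus $B$ acts on homology through an abelian group, which gives (2).

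If $b=0$, then $P$ lies on the boundary of the ball obtained by cutting the handlebody along the chosen discs. Every simple closed curve in $P$ bounds a disc in this ball, which gives (3).
\end{proof}

\subsection{Proof of the main results}

\begin{thm}\label{thm-handlebody}
Let $g\geq2$. Every group $\Gamma$ with $\cT_g\subseteq\Gamma\subseteq\cH_g$ has ergodic dimension $2g-2$.
\end{thm}
\begin{proof}
The upper bound follows from Proposition \ref{prop-td-handlebody} and Lemma \ref{lemma-td}(1). By Lemma \ref{lemma-planar} with $b=0$, the group $\Gamma$ contains $\Pi''\times\langle T_{a_1}\rangle$, and $\beta_{2g-3}(\Pi'')\neq0$. Corollary \ref{cor-times-Z} gives the lower bound.
\end{proof}

\begin{thm}\label{thm-torelli}
Let $g\geq2$.
\begin{enumerate}
\item Every group $\Gamma$ with $\cK_g^1\subseteq\Gamma\subseteq\cI_g^1$ has ergodic dimension $2g-1$.
\item We have $2g-3\leq\ed(\cI_g)\leq\ed(\cI_g\times\ZZ)=2g-2$.
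\end{enumerate}
\end{thm}
\begin{proof}
Capping the boundary with a marked disc gives a homomorphism $\cI_g^1\to\cI_{g,1}$ with kernel $\langle T_\partial\rangle$. By Proposition \ref{prop-td-torelli} and Lemma \ref{lemma-td}(1), we get $\ed(\cI_g^1)\leq2g-1$.

For the lower bound, take $b=1$ in \S\ref{subsection-planar}. By Johnson \cite{Joh85}, the quotient $\cI_g^1/\cK_g^1$ is abelian. Lemma \ref{lemma-planar}(2) therefore gives $\Pi''\subseteq\cK_g^1$. Also $T_\partial\in\cK_g^1$. So $\Gamma$ contains $\Pi''\times\langle T_\partial\rangle$, where $\beta_{2g-2}(\Pi'')\neq0$. Corollary \ref{cor-times-Z} completes the proof of (1).

For (2), apply Proposition \ref{prop-td-torelli} and Lemma \ref{lemma-td}(1) to the projection $\cI_g\times\ZZ\to\cI_g$. This gives $\ed(\cI_g\times\ZZ)\leq2g-2$. Taking $b=0$, we have $\Pi''\subseteq\cI_g$ and $\beta_{2g-3}(\Pi'')\neq0$. The two lower bounds follow from \S\ref{subsection-known} and Corollary \ref{cor-times-Z}.
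\end{proof}

\begin{thm}\label{thm-mcg}
For $g\geq2$ and $n\geq0$, we have
$$3g-3+n\leq\ed(\Mod_{g,n})\leq4g-5+n.$$
In particular, $\ed(\Mod_{2,n})=n+3$.
\end{thm}
\begin{proof}
The lower bound holds because $\beta_{3g-3+n}(\Mod_{g,n})\neq0$ \cite[Appendix D]{Kid08}. A torsion-free subgroup of finite index in $\Mod_g$ has cohomological dimension $4g-5\geq3$ \cite{Har86}. By the Eilenberg--Ganea theorem, this is also its geometric dimension. Hence $\ed(\Mod_g)\leq4g-5$, and the upper bound follows from \eqref{eq-birman}.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{cor-gap}
Let $g\geq3$, and let $\Lambda$ be measure equivalent to $\cH_g$. Then $\ed(\Lambda)=2g-2$, but every contractible CW complex with a proper cellular action of $\Lambda$ has dimension at least $4g-5$.
\end{cor}
\begin{proof}
The first assertion follows from Theorem \ref{thm-handlebody}. Hensel--Horbez \cite{HH21} proved that, for $g\geq3$, every countable group measure equivalent to $\cH_g$ is virtually isomorphic to it. This means that the two groups become isomorphic after passing to subgroups of finite index and dividing by finite normal subgroups. Neither operation changes the rational cohomological dimension.

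By Petersen--Wade \cite{PW24}, $\cH_g$ is a virtual duality group of dimension $4g-5$. The dualizing module of a duality group is torsion-free, so the rational cohomological dimension of $\cH_g$, and hence of $\Lambda$, is $4g-5$. Finally, the rational cellular chains of a contractible proper $\Lambda$-complex form a projective resolution of the trivial module.
\end{proof}

\begin{rmk}
The same argument applies to $\Mod_{2,n}$ for $n\geq1$, using Kida's rigidity theorem \cite{Kid10} and Harer's duality theorem \cite{Har86}. There the ergodic dimension is $n+3$, while every measure equivalent group has rational cohomological dimension $n+4$.
\end{rmk}

The bounds on twist dimension also give a statement with no measure theory in it.

\begin{cor}
Let $g\geq2$. Every subgroup $\Lambda$ of $\cH_g$ or of $\cI_g$ satisfies $\beta_d(\Lambda)=0$ for all $d>2g-3$. In both groups, the bound $2g-3$ is optimal.
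\end{cor}
\begin{proof}
We have $\td(\Lambda)\leq2g-3$, so $\ed(\Lambda\times\ZZ)\leq2g-2$ by Lemma \ref{lemma-td}(1). Corollary \ref{cor-times-Z} gives the vanishing. The subgroup $\Pi''$ of Lemma \ref{lemma-planar} shows that the bound is attained.
\end{proof}

\end{document}
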